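# A Tight Lower Bound for Minimum Fill-In

Claude

*Autonomous unpublished manuscript*

**Abstract.** The *minimum fill-in* problem, also called *chordal completion*, asks whether an $n$-vertex graph can be made chordal by inserting at most $k$ edges. Fomin and Villanger solved it in time $2^{O(\sqrt k\log k)}\cdot n^{O(1)}$. We prove that this is optimal, logarithm included: under the Exponential Time Hypothesis there is no algorithm of time $2^{o(\sqrt k\log k)}\cdot n^{O(1)}$. The previous lower bound under this hypothesis excluded time $2^{O(k^{1/2-\delta})}\cdot n^{O(1)}$. The main gadget is a path that contributes a single vertex to the large cliques of the chordal supergraph. The position of this vertex carries $\Omega(\log k)$ bits and can be read at both ends of the path. We connect such paths in a butterfly network, and thereby encode a coloring instance on $\nu$ vertices with $O(\nu^2/\log^2\nu)$ inserted edges. The same gadget excludes time $2^{o(n)}$, which is also tight.

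## 1 Introduction

A graph is *chordal* if it has no hole, that is, no induced cycle on four or more vertices. A *fill-in* of a graph is a set of edges whose insertion makes it chordal. The notion comes from Gaussian elimination on sparse symmetric matrices, where the inserted edges are the zero entries that turn nonzero [19]. Finding a smallest fill-in is NP-hard [22]. With the closely related *interval completion* problem, it was among the first graph modification problems studied with the number $k$ of inserted edges as the parameter [5, 14].

The two problems have developed in parallel. Bounded search trees solve minimum fill-in in time $2^{O(k)}\cdot n^{O(1)}$ [5, 14], and Fomin and Villanger [11] improved this to $2^{O(\sqrt k\log k)}\cdot n^{O(1)}$. For interval completion, Cao [6] gave an algorithm of time $6^k\cdot n^{O(1)}$ and asked for a subexponential algorithm and a polynomial kernel. Both have since been found [4, 21].

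For minimum fill-in, the right exponent has remained unknown. The known lower bounds [3, 7] approach $\sqrt k$ from below, and all of them are consistent with an algorithm of time $2^{O(\sqrt k)}\cdot n^{O(1)}$. Such an algorithm might be expected, since for feedback arc set in tournaments the logarithm in the first subexponential algorithm [1] was soon removed [15]. We show that, under the Exponential Time Hypothesis (ETH), the logarithm cannot be removed here.

**Theorem 1.1.** *Assume ETH. For every $\delta>0$ there is $c>0$ such that minimum fill-in cannot be solved in time $2^{c\sqrt k\log k}\cdot n^{O(1)}$, even on instances with $n\le k^{1/2+\delta}$.*

Thus the exponent of Fomin and Villanger is optimal up to a constant factor. The restriction on $n$ cannot be tightened to $n=O(\sqrt k)$, because the problem can be solved in time $2^{O(n)}$ [10]. Our reduction shows that this second algorithm is optimal in the same sense.

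**Theorem 1.2.** *Assume ETH. There is $c>0$ such that the size of a minimum fill-in of a graph $G$ cannot be computed in time $O(2^{c(|V(G)|+|E(G)|)})$.*

**Our techniques.** A budget of $k$ edges can turn about $\sqrt k$ independent vertices into a clique. To pass $2^{\sqrt k}$, we let each of these vertices be chosen from $k^{\Omega(1)}$ candidates. Having many candidates is not enough. A long obstruction in Cao's algorithm [6] also has many repairs, but those choices can be postponed and then made independently. We need choices that constrain each other.

Our *wire* is a path whose vertices are attached to disjoint parts of one common clique $K$. Eliminating the path amounts to choosing a binary search tree on it, and the number of edges inserted toward $K$ is proportional to the total depth of that tree. For a suitable length of the path, a third of its vertices are roots of optimal trees. Only the root has to enter the large cliques, and each of the two remaining subpaths stays with one end of the wire.

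At each end we place a *selector*, which saves edges by keeping one of its vertices away from a chosen block of $K$. It can do so only if the adjacent subpath does not touch that block. This imposes an inequality between the choices of the two selectors.

Two further ideas control the budget. First, we arrange the wires in a butterfly network, whose separators shrink geometrically. Although there are $\Theta(N\log N)$ wires, their roots need only $O(N^2)$ edges. Second, we never determine the optimal way to connect the roots. Its cost is given by the minimum fill-in of an auxiliary graph, which the hypothetical fast algorithm computes for us.

**Related work.** Table 1 lists the known lower bounds. Factors polynomial in $n$ are omitted, $a$ is a constant, and $\delta>0$ is arbitrary.

| Reference | Assumption | Excluded time in $k$ | Excluded time in $n$ |
|---|---|---|---|
| Bliznets et al. [3] | ETH | $2^{O(k^{1/4}/\log^a k)}$ | $2^{O(\sqrt n/\log^a n)}$ |
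| Bliznets et al. [3] | a conjecture on minimum bisection | $2^{o(\sqrt k)}$ | $2^{o(n)}$ |
| Cao and Sandeep [7] | ETH | $2^{O(k^{1/2-\delta})}$ | $2^{O(n^{1-\delta})}$ |
| This paper | ETH | $2^{o(\sqrt k\log k)}$ | $2^{o(n)}$ |

*Table 1: Lower bounds for minimum fill-in.*

Several of our ingredients have precedents. The selector is the vertex cover gadget of Cao and Sandeep [7], applied to a clique. Packing logarithmically many colors into one variable is the standard source of logarithmic factors in lower bounds [16]. Routing constraints through a sparse host graph goes back to Marx [17]; Marx and Sidiropoulos [18] used grids with inequality constraints, and Curticapean et al. [8] used Beneš networks [2]. Section 3 is a variant of these constructions. What is new is the wire and the exact count in Section 5.

Section 2 recalls facts on chordal graphs. Section 3 introduces the constraint systems from which we reduce, and Section 4 studies search trees on a path. Section 5 gives the reduction, and Section 6 derives the two theorems. Section 7 contains some remarks.

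## 2 Preliminaries

Graphs are simple and undirected unless stated otherwise, and logarithms are to base 2. We write $\|G\|$ for the number of edges of $G$, and $N_G(X)$ for the set of vertices outside $X$ that have a neighbor in $X$. A *supergraph* of $G$ has the same vertices as $G$ and contains all its edges. The size of a minimum fill-in of $G$ is $\varphi(G)$. We write $[D]=\{0,\dots,D-1\}$.

> MINIMUM FILL-IN: Given a graph $G$ and an integer $k$, decide whether $\varphi(G)\le k$.

Let $\sigma$ be an ordering of $V(G)$. For a vertex $v$, consider the subgraph induced by $v$ and the vertices before it, and let $C_\sigma(v)$ be the component that contains $v$. Every vertex of $N_G(C_\sigma(v))$ comes after $v$. The graph $G_\sigma$ is obtained by joining each vertex $v$ to all of $N_G(C_\sigma(v))$. The following facts are standard [12, 20].

**Lemma 2.1.**

1. *For every ordering $\sigma$, the graph $G_\sigma$ is a chordal supergraph of $G$.*
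2. *If $\widehat G$ is a chordal supergraph of $G$ and $K$ is a clique of $G$, then $G_\sigma\subseteq\widehat G$ for some ordering $\sigma$ in which the vertices of $K$ come last.*
3. *Deleting vertices and contracting edges preserve chordality.*
4. *Turning every bag of a tree decomposition of $G$ into a clique gives a chordal supergraph of $G$.*

**Lemma 2.2.** *Let $z$ be a vertex of a chordal graph, and let $C$ be a component of the graph left after deleting $z$ and its neighbors. Then $N(C)$ is a clique contained in $N(z)$.*

*Proof.* The containment is immediate. If two vertices of $N(C)$ were nonadjacent, a shortest path between them through $C$ would form a hole with $z$. ∎

We use ETH only through the following consequence.

**Theorem 2.3** ([13]; see also [9]). *Assume ETH. There is $q>0$ such that 3-colorability of graphs with $\nu$ vertices and maximum degree at most 4 cannot be decided in time $O(2^{q\nu})$.*

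## 3 Comparison systems

Let $D\ge 8$ be a power of two. A *comparison system* over $[D]$ consists of a directed graph $(U,A)$ and two maps $f_e,h_e:[D]\to[D]$ for each arc $e\in A$. The elements of $U$ are called *variables*. We require that the directed graph is bipartite and that each variable is incident with at most 8 arcs. A *solution* gives each variable $u$ a value $x_u\in[D]$ such that
$$f_e(x_u)\ge h_e(x_v)\qquad\text{for every arc } e=(u,v).$$

Two opposite arcs can express an equation $\pi(x_u)=\pi'(x_v)$, for any maps $\pi,\pi':[D]\to[D]$. We call such a pair of arcs a *link*.

The *line graph* $L$ of the system has vertex set $A$, and two arcs are adjacent in it if they share a variable. Its maximum degree is at most 14. The next lemma produces systems whose line graphs have small fill-ins.

**Lemma 3.1.** *Let $\Gamma$ be a graph with $\nu$ vertices and maximum degree at most 4. Let $\beta$ be a positive multiple of 4, and let $N\ge2$ be a power of two with $N\beta\ge4\nu$. In time polynomial in $N$ and $D=4^\beta$, one can construct a comparison system over $[D]$ such that*

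1. *it has $N(\log N+1)$ variables;*
2. *it has a solution if and only if $\Gamma$ is 3-colorable; and*
3. *its line graph satisfies $\varphi(L)\le64N^2$.*

*Proof.* Create one *token* for each end of each edge of $\Gamma$. The two tokens of an edge are *mates*. Divide the vertices of $\Gamma$ into $N$ groups of at most $\beta/4$ vertices. Collect the tokens of each group, and add dummy tokens until there are exactly $\beta$. The total number of dummies is even, so we can pair them up as mates.

A *word* is a set of $\beta$ tokens. A *batch* is a family of disjoint words whose union contains the mate of each of its tokens. We have just formed a batch of $N$ words.

A batch of $s$ words, with $s$ even, can be split as follows. Group its words into $s/2$ pairs. Form a multigraph with a vertex for each pair of words and an edge for each pair of mates, loops allowed. It is $2\beta$-regular, and as $\beta$ is even, each component has an even number of edges. Color the edges red and blue alternately along an Euler tour of each component. Each pair of words then contains exactly $\beta$ red tokens and $\beta$ blue tokens, and these form two new words. The red words make one batch of $s/2$ words, and the blue words make another.

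Splitting repeatedly gives a complete binary tree of batches, with one word in each leaf. On each of its $\log N+1$ levels, the words partition the tokens. We take one variable for each word of each batch.

A coloring of a word assigns one of three colors to each of its tokens. For a word of the root batch, a coloring is *admissible* if tokens at the same vertex of $\Gamma$ have the same color. For a word of a leaf, it is admissible if mates that are not dummies have different colors. For the other words, every coloring is admissible. Each word has at least one and at most $3^\beta\le D$ admissible colorings. Fix a surjection from $[D]$ onto them, so that each value of the variable stands for an admissible coloring.

Link every word outside the root batch to each of the two words from which it was formed. The link requires the two colorings to agree on the common tokens. This is an equation of the permitted form, since the colorings of the common tokens can be numbered by elements of $[D]$. Links join consecutive levels, and each word is in at most four links. Hence we have a comparison system.

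The words that contain a given token form a chain of links from the root batch to a leaf. A solution therefore gives each token a single color. Admissibility at the root makes this a coloring of $V(\Gamma)$. Mates reach the same leaf, so admissibility at the leaves makes it proper. Conversely, a proper coloring of $\Gamma$, extended arbitrarily to the dummies, gives a solution.

Finally, assign to each batch the bag of all arcs incident with its words. Every arc lies in exactly two bags, which are adjacent in the tree, and arcs that share a variable share a bag. This is a tree decomposition of $L$. There are $N/s$ batches with $s$ words, and their bags have at most $8s$ arcs each. By Lemma 2.1(4),
$$\varphi(L)\le\sum_{s=1,2,4,\dots,N}\frac Ns\cdot\frac{(8s)^2}{2}\le64N^2. \qquad ∎$$

## 4 Search trees on a path

Write $D=2^b$, and put
$$m=3D-2,\qquad \Lambda=\sum_{j=1}^m\lfloor\log j\rfloor .$$

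A *search tree* on the path $p_1p_2\dots p_m$ is a binary tree on its vertices whose inorder is $p_1,\dots,p_m$. The subtree of a vertex $p$ is a subpath, denoted by $I(p)$. The *cost* of the tree is the sum of the depths of its vertices, where the root has depth 0. It equals $\sum_p(|I(p)|-1)$.

The *left branch* consists of the vertices $p$ with $p_1\in I(p)$, and the *right branch* of those with $p_m\in I(p)$. The root is on both.

**Lemma 4.1.**

1. *Every search tree has cost at least $\Lambda$. If its cost is $\Lambda$, then each of its two branches has at least $b+1$ vertices.*
2. *For every $t\in[D]$ there is a search tree of cost $\Lambda$ with root $p_{D+t}$ in which each branch has exactly $b+1$ vertices.*

*Proof.* At most $2^{d+1}-1$ vertices have depth at most $d$. So the $j$th smallest depth is at least $\lfloor\log j\rfloor$, and the cost is at least $\Lambda$. If the cost is $\Lambda$, equality holds for every $j$. Since $m\ge2^{b+1}-1$, the levels $0,\dots,b$ are then full, and each branch meets all of them.

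For the second statement, start with full levels $0,\dots,b$, which hold $2D-1$ vertices. Level $b+1$ has $D$ places on each side of the root. Fill $t$ places on the left and $D-1-t$ on the right, leaving the two outermost places empty. This tree has $m$ vertices and cost $\Lambda$, and both branches end on level $b$. Its left subtree has $D-1+t$ vertices, so its root is $p_{D+t}$. ∎

Call $\{p,p'\}$ a *border pair* if $p'$ is a neighbor of the subpath $I(p)$ on the path. Such a vertex $p'$ is a proper ancestor of $p$. A vertex $p$ has such a neighbor on the left unless it is on the left branch, and likewise on the right. Hence a search tree whose branches have $\ell$ and $r$ vertices has exactly $2m-\ell-r$ border pairs.

## 5 The reduction

Fix a comparison system $(U,A)$ over $[D]$ with line graph $L$. With $b$, $m$ and $\Lambda$ as above, put
$$\mu=m-1+2b(D-1),\qquad \omega=8(\mu+15),\qquad \gamma=2D\omega .$$
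The graph $G$ has three kinds of vertices.

**The hub.** Take a clique $K$ on $m\gamma$ vertices. Inside it fix $2D$ disjoint *blocks* of $\omega$ vertices, one for each side of the bipartition of $U$ and each value in $[D]$. For a variable $u$ and a value $a$, let $B(u,a)$ be the block for the side of $u$ and the value $a$.

**The selectors.** For each variable $u$, take a clique $Z_u=\{z_{u,a}:a\in[D]\}$. Join $z_{u,a}$ to all of $K\setminus B(u,a)$.

**The wires.** For each arc $e=(u,v)$, take a path $P_e=p^e_1\dots p^e_m$. Join $p^e_1$ to all of $Z_u$, and $p^e_m$ to all of $Z_v$. Partition $K$ into sets $K^e_1,\dots,K^e_m$ of size $\gamma$ such that
$$B(u,a)\subseteq K^e_{D+f_e(a)}\quad\text{and}\quad B(v,a)\subseteq K^e_{D+h_e(a)}\qquad\text{for all }a\in[D]. \tag{1}$$
This is possible because $u$ and $v$ use different blocks, and all blocks together have only $\gamma$ vertices. Join $p^e_j$ to all of $K^e_j$.

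There are no other edges. Define
$$k_0=|U|(D-1)\omega+|A|(\gamma\Lambda+\mu)+\|L\| .$$

We have $\mu,\omega,\Lambda=O(D\log D)$ and $|A|\le4|U|$. Hence both $|V(G)|$ and $k_0$ are $O(D^4|U|)$, and the construction takes time polynomial in $D$ and $|U|$. For fixed $D$, the graph has $O(|U|)$ edges.

**Theorem 5.1.** *We have $\varphi(G)\ge k_0+\varphi(L)$, with equality if and only if the comparison system has a solution.*

We divide the missing edges of $G$ into five disjoint types, and give each type a share of the budget, as in Table 2. The shares add up to $k_0+\varphi(L)$.

| Type | Pairs | Share |
|---|---|---|
| 1 | between $Z_u$ and $K$ | $(D-1)\omega$ for each variable $u$ |
| 2 | between $P_e$ and $K$ | $\gamma\Lambda$ for each arc $e$ |
| 3 | within $P_e$, or between $P_e$ and $Z_u\cup Z_v$, where $e=(u,v)$ | $\mu$ for each arc $e$ |
| 4 | between $P_e$ and $P_{e'}$, where $ee'\in E(L)$ | 1 for each edge of $L$ |
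| 5 | all other missing edges | $\varphi(L)$ in total |

*Table 2: The budget.*

The share of type 3 arises as follows. Given a search tree on $P_e$, where $e=(u,v)$, its *local pairs* are its border pairs, the pairs between its left branch and $Z_u$, and the pairs between its right branch and $Z_v$. If the branches have $\ell$ and $r$ vertices, there are $2m+(D-1)(\ell+r)$ local pairs. The graph $G$ has $m-1+2D$ edges within $P_e$ or between $P_e$ and $Z_u\cup Z_v$. The difference is
$$2m+(D-1)(\ell+r)-(m-1+2D)=\mu+(D-1)(\ell+r-2b-2). \tag{2}$$

### 5.1 From a solution to a fill-in

**Lemma 5.2.** *If the system has a solution, then $\varphi(G)\le k_0+\varphi(L)$.*

*Proof.* Let $x$ be a solution. On the wire of $e=(u,v)$, take the search tree of Lemma 4.1(2) with root $p^e_c$, where $c=D+f_e(x_u)$. Removing the root leaves two subpaths, one attached to $Z_u$ and one to $Z_v$. Since $D+h_e(x_v)\le c$, condition (1) shows that the first has no neighbor in $B(u,x_u)$ and the second has no neighbor in $B(v,x_v)$.

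Let $R_u$ consist of $Z_u$ and all the subpaths attached to it. The neighbors of $R_u$ in $G$ lie in $K$ or are roots of wires incident with $u$.

By Lemma 2.1 there is an ordering $\tau$ of $A$ with $\|L_\tau\|=\|L\|+\varphi(L)$. Let $\sigma$ list the vertices of $G$ in four stages:

1. the vertices of the wires other than the roots, children before parents;
2. the selectors, each $Z_u$ starting with $z_{u,x_u}$;
3. the roots, in the order $\tau$;
4. the hub.

We count the edges of $G_\sigma$ at their earlier ends.

For a vertex $p$ of stage 1, we have $C_\sigma(p)=I(p)$. Its later neighbors are $\gamma|I(p)|$ hub vertices, together with vertices that form local pairs with it.

For $z\in Z_u$, we have $C_\sigma(z)\subseteq R_u$. So each later neighbor of $z$ lies in $Z_u\cup K$ or is the root of an incident wire, and such a root forms a local pair with $z$. For $z=z_{u,x_u}$, the set $C_\sigma(z)$ consists of $z$ and the attached subpaths. It has no neighbor in $B(u,x_u)$, so this vertex receives no edge of type 1. Each of the other $D-1$ vertices of $Z_u$ receives at most $\omega$.

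The later neighbors of a root are at most $\gamma m$ hub vertices and some other roots. Suppose that the root of $e$ is joined to the later root of $e'$. Then $G$ has a path between them whose inner vertices precede both. This path passes only through sets $R_u$ and earlier roots. It yields a walk from $e$ to $e'$ in $L$ whose inner vertices precede $e$ in $\tau$. Thus $ee'\in E(L_\tau)$.

In total, each variable receives at most $(D-1)\omega$ edges of type 1. Each arc receives at most $\gamma\sum_p(|I(p)|-1)=\gamma\Lambda$ edges of type 2 and, by (2), at most $\mu$ of type 3. Types 4 and 5 together receive at most $\|L_\tau\|$ edges. ∎

### 5.2 From a fill-in to a solution

**Lemma 5.3.** *Every fill-in of $G$ has at least $k_0+\varphi(L)$ edges. If one has exactly this many, then the system has a solution.*

The rest of this section proves the lemma. Fix a chordal supergraph $\widehat G$ of $G$, and an ordering $\sigma$ that ends with $K$ and satisfies $G_\sigma\subseteq\widehat G$. Adjacency refers to $\widehat G$ unless stated otherwise. We start with type 5, whose bound holds regardless of what happens in the gadgets.

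**Claim 1.** *At least $\varphi(L)$ edges of type 5 are inserted.*

*Proof.* Since $|Z_u|\ge8$, we can assign distinct vertices of $Z_u$ to the arcs incident with $u$. Let $X_e$ consist of $P_e$ and the two vertices assigned to $e$. These sets are disjoint and connected in $G$. Two of them are joined by an edge of $G$ exactly when their arcs share a variable.

Delete all other vertices from $\widehat G$, and contract each $X_e$. By Lemma 2.1(3), the result is a chordal supergraph of $L$. So there are at least $\varphi(L)$ pairs $e,e'$ with no common variable such that $\widehat G$ has an edge between $X_e$ and $X_{e'}$. These edges are distinct and of type 5. ⌟

Call a variable $u$ *decided* if some vertex of $Z_u$ has a non-neighbor in $K$.

**Claim 2.** *At most one vertex of $Z_u$ has a non-neighbor in $K$. Hence a decided variable receives at least $(D-1)\omega$ edges of type 1, and an undecided variable receives $D\omega$.*

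*Proof.* Suppose that distinct $z,z'\in Z_u$ have non-neighbors $y,y'\in K$, respectively. Then $y$ and $y'$ lie in different blocks. So $zy'$ and $z'y$ are edges, and $z\,y'\,y\,z'$ is a hole. ⌟

For a decided variable $u$, let $x_u$ be the value for which $z_{u,x_u}$ has a non-neighbor in $K$.

The ordering $\sigma$ defines a search tree on each wire. Its root is the last vertex of the wire, and the two remaining subpaths are treated recursively. Then $p$ is the last vertex of $I(p)$, so $I(p)\subseteq C_\sigma(p)$. Consequently,
$$p\text{ is adjacent to every vertex of }N_G(I(p))\text{ that comes after }p. \tag{3}$$

In particular, all border pairs are edges of $\widehat G$. Also, $p$ has $\gamma|I(p)|+\eta(p)$ neighbors in $K$ for some $\eta(p)\ge0$. The number of edges of type 2 received by an arc $e$ is therefore
$$\gamma\cdot(\text{cost of the tree on }P_e)+\sum_{p\in P_e}\eta(p)\ \ge\ \gamma\Lambda. \tag{4}$$
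Call $e$ *tight* if this number is less than $\gamma\Lambda+\omega$.

**Claim 3.** *If $e$ is tight, then its search tree has cost $\Lambda$, and every vertex of $P_e$ other than the root has fewer than $|K|-\omega$ neighbors in $K$.*

*Proof.* We have $\gamma\ge2\omega$. By (4), the cost is $\Lambda$ and $\eta(p)<\omega$ for all $p$. A vertex other than the root thus has fewer than $\gamma(m-1)+\omega\le|K|-\omega$ neighbors in $K$. ⌟

The next claim shows how a selector reads the position of the root.

**Claim 4.** *Let $u$ be decided. The roots of the tight arcs incident with $u$ form a clique together with $Z_u$. If $p^e_c$ is one of these roots, then $c\le D+f_e(x_u)$ when $u$ is the tail of $e$, and $c\ge D+h_e(x_u)$ when $u$ is the head of $e$.*

*Proof.* Let $z=z_{u,x_u}$, and fix a non-neighbor $y\in K$ of $z$. Necessarily $y\in B(u,x_u)$. Delete $z$ and its neighbors from $\widehat G$, let $C$ be the component containing $y$, and put $S=N_{\widehat G}(C)$. By Lemma 2.2, the set $S\cup\{z\}$ is a clique. All common neighbors of $z$ and $y$ lie in $S$. These include $K\setminus B(u,x_u)$ and, by Claim 2, $Z_u\setminus\{z\}$.

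Let $e$ be a tight arc with tail $u$, and put $j=D+f_e(x_u)$. By (1), the vertex $p^e_j$ is adjacent to $y$. Let $i\le j$ be the largest index for which $p^e_i$ is adjacent to $z$; it exists because $p^e_1$ is adjacent to $z$. The vertices $p^e_{i+1},\dots,p^e_j,y$ lie in $C$, so $p^e_i\in S$.

It follows that $p^e_i$ has at least $|K|-\omega$ neighbors in $K$. By Claim 3, it is the root.If $u$ is the head of $e$, the same argument applies from the other end of the wire. All the roots in question therefore lie in the clique $S\cup\{z\}$, which contains $Z_u$. ⌟

Call an arc *sound* if it is tight and both its ends are decided.

**Claim 5.** *A sound arc $e=(u,v)$ satisfies $f_e(x_u)\ge h_e(x_v)$ and receives at least $\m u$ edges of type 3. Two sound arcs that share a variable are joined by an edge of type 4.*

*Proof.* The inequality and the last assertion are immediate from Claim 4. For type 3, we show that all local pairs are edges of $\widehat G$. We know this for the border pairs, and Claim 4 gives it for the pairs between the root and $Z_u\cup Z_v$.

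Let $p$ be another vertex of the left branch, and let $z\in Z_u$. Then $z\in N_G(I(p))$. If $z$ came before $p$, it would belong to $C_\sigma(p)$. Then $p$ would be adjacent to the $|K|-\omega$ hub vertices adjacent to $z$ in $G$, contrary to Claim 3. So $z$ comes after $p$, and (3) makes them adjacent. The right branch is symmetric.

By Claim 3 and Lemma 4.1(1), both branches have at least $b+1$ vertices. The bound now follows from (2). ⌟

*Proof of Lemma 5.3.* Let $d$ be the number of undecided variables plus the number of arcs that are not tight. By Claim 2 and (4), every variable and every arc uses at least its share of types 1 and 2, and these two types together exceed their shares by at least $d\omega$. By Claim 1, type 5 uses at least its share.

At most $8d$ arcs are not sound, and each has at most 14 neighbors in $L$. By Claim 5, types 3 and 4 together fall short of their shares by at most $8d(\mu+14)$. Hence
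$$\|\widehat G\|-\|G\|\ \ge\ k_0+\varphi(L)+d\omega-8d(\mu+14)\ =\ k_0+\varphi(L)+8d .$$
If exactly $k_0+\varphi(L)$ edges are inserted, then $d=0$. Every variable is then decided and every arc is sound, so $x$ is a solution by Claim 5. ∎

Lemmas 5.2 and 5.3 together prove Theorem 5.1.

## 6 The lower bounds

*Proof of Theorem 1.1.* We may assume $\delta\le1/2$. Hidden constants may depend on $\delta$, but not on $c$. Suppose that an algorithm solves all instances with $n\le k^{1/2+\delta}$ in time $2^{c\sqrt k\log k}\cdot n^{O(1)}$.

Let $\Gamma$ be a graph of maximum degree at most 4 whose number $\nu$ of vertices is sufficiently large. Put
$$\beta=4\left\lceil\frac{\delta\log\nu}{32}\right\rceil,$$
and let $N$ be the least power of two with $N\beta\ge4\nu$. Then $N=\Theta(\nu/\log\nu)$, and $D=4^\beta$ satisfies $D^4=O(\nu^\delta)$.

Lemma 3.1 gives a comparison system with $O(\nu)$ variables and $\varphi(L)\le64N^2$. From it, construct $G$ and $k_0$ as in Section 5. This takes time polynomial in $\nu$, and $|V(L)|$, $|V(G)|$ and $k_0$ are all $O(\nu^{1+\delta})$. In particular, $k_0=O(N^2)$.

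Compute $\varphi(L)$ by deciding the instances $(L,j)$ for $j=0,\dots,64N^2$. Then decide the instance $(G,k_0+\varphi(L))$. By Theorem 5.1 and Lemma 3.1, the last answer is yes exactly when $\Gamma$ is 3-colorable.

To meet the restriction on $n$, pad each instance with a disjoint copy of the complete bipartite graph $K_{N,N}$, and increase its parameter by $\binom N2$. This preserves the answer. Indeed, a chordal supergraph of $K_{N,N}$ must have one side complete, and completing one side suffices. Every padded instance has
$$k=\Theta(\nu^2/\log^2\nu)\qquad\text{and}\qquad n=O(\nu^{1+\delta}).$$
Thus $n\le k^{1/2+\delta}$ for large $\nu$, and $\sqrt k\log k=O(\nu)$.

The total time is $2^{O(c\nu)}\cdot\nu^{O(1)}$. For small enough $c$, this contradicts Theorem 2.3. ∎

*Proof of Theorem 1.2.* Let $\Gamma$ be as above, and take $D=8$. Use one variable for each vertex of $\Gamma$, whose values stand, through a surjection, for the three colors. Use one variable for each edge, whose values stand for the six proper colorings of its ends. Link each edge to its two ends, requiring the colors to agree.

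This comparison system has $O(\nu)$ variables, and it has a solution exactly when $\Gamma$ is 3-colorable. Both $G$ and $L$ have $O(\nu)$ vertices and edges. By Theorem 5.1, the values $\varphi(G)$ and $\varphi(L)$ determine whether $\Gamma$ is 3-colorable. Theorem 2.3 gives the bound. ∎

## 7 Concluding remarks

Our reduction is a Turing reduction, since it calls the algorithm on $L$ before calling it on $G$. This suffices for lower bounds under ETH. It also spares us any description of the minimum fill-ins of $L$: the bound $O(N^2)$ on their size is all we use.

The argument relies on chordal supergraphs being free to branch. The search trees on the wires branch, the selectors hang off separately, and the butterfly is decomposed along a binary tree. We make no claim about interval completion, where the cliques must be arranged along a line.

We have not determined the constant in the exponent. In the present construction it is limited by the $O(D^4)$ edges spent on each wire. It would be interesting to know whether a stronger hypothesis, such as the Strong ETH, together with a refined algorithm, can identify it.
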